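\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defin}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Lo}{\mathcal{L}}

\begin{document}

\title{Marking the Arrows of a Self-Repelling Walk and\\ Universality of the True Self-Repelling Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The true self-repelling motion (TSRM) of T\'oth and Werner is believed to be the scaling limit of a large class of one-dimensional walks that are pushed by the gradient of their own local time. The known proofs of this, and of the exponent $2/3$, apply to special rules under which the local time profile is a Markov chain in the space variable. We prove convergence to the TSRM for every reflection symmetric rule of finite range that is close enough to T\'oth's rule of bond repulsion. The perturbation is fixed and does not vanish with the scale. This confirms a prediction of Erschler, T\'oth and Werner for an open set of their parameters. The proof borrows the picture of marking and switching from Newman, Ravishankar and Schertzer. The steps of the walk are the arrows of a discrete web, and the perturbed web is obtained from the solvable one by switching arrows near independently marked points. We show that the paths of the switched web again converge to coalescing Brownian motions.
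\end{abstract}

\section{Introduction}

In \cite{TW98}, T\'oth and Werner built from coalescing Brownian motions a continuous process, the true self-repelling motion (TSRM), whose displacement at time $t$ is of order $t^{2/3}$. They proposed it as the scaling limit of one-dimensional walks that avoid the places they have often visited, a class of models going back to Amit, Parisi and Peliti \cite{APP83}. The limit should not depend on the details of the repulsion. The existing proofs do depend on them. They need the local time profile to be exactly a Markov chain in space, and that structure is lost as soon as the walk looks one edge further.

The purpose of this paper is to prove convergence to the TSRM without that structure, for an open set of rules of any given finite range. Our approach is loosely analogous to the marking of the Brownian web introduced by Newman, Ravishankar and Schertzer \cite{NRS10}.

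\subsection{Walks, Arrows and Marks}

{\bf The Walk.}
Fix $\beta>0$ and an integer $r\ge1$. Let $X$ be a nearest neighbor walk on $\Z$ with $X_0=0$. We call $\{x,x+1\}$ the edge $x$ and write $\ell_t(x)$ for the number of its crossings up to time $t$. At time $t$ the walk sees the gradients
$$g=(g_j)_{|j|\le r},\qquad g_j=\ell_t(X_t+j)-\ell_t(X_t+j-1),$$
and it moves according to
\begin{equation}\label{rule}
\P(X_{t+1}=X_t+1\mid X_0,\dots,X_t)=\frac{1}{1+e^{\beta g_0+F(g)}}.
\end{equation}
Put $g^*_j=-g_{-j}$ and $\|g\|=\max_j|g_j|$. We assume only that
\begin{equation}\label{ass}
F(g^*)=-F(g),\qquad |F(g)|\le\e\,(1+\|g\|).
\end{equation}
The first condition is left-right symmetry. Our main result, Theorem \ref{main}, states that if $\e\le\e_0(\beta,r)$, then for some $\s>0$ the process $n^{-1}X_{\lfloor\s n^{3/2}t\rfloor}$ converges to the TSRM.

\medskip
{\bf Earlier Work.}
The case $F=0$ is the walk of T\'oth \cite{T95}, who proved a Ray--Knight theorem for it and identified the exponent $2/3$. T\'oth and Vet\H{o} \cite{TV11} did the same for a continuous time walk with site repulsion. Convergence of the whole path was proved by Newman and Ravishankar \cite{NR06} for a simplified lattice model from \cite{TW98}, and by Kosygina and Peterson \cite{KP25} for T\'oth's walk. In all these works the moves made at different sites, or across different edges, decouple. For a self-repelling diffusion without this property, Tarr\`es, T\'oth and Valk\'o \cite{TTV12} bounded the mean square displacement between $t^{5/4}$ and $t^{3/2}$, in the sense of Laplace transforms. To our knowledge the exponent $2/3$ was not known for any rule (\ref{rule}) that couples neighboring sites.

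\medskip
{\bf Marks and $(1,2)$ Points.}
A $(1,2)$ point of the Brownian web is a point where a forward path and a backward path touch. The idea of \cite{NRS10} is that these points take the place of the arrows of a lattice web. If they are marked in a Poissonian way, then switching at the marks gives another Brownian web, and branching at the marks gives the Brownian net of \cite{SS08}. On a lattice with $n$ columns, this corresponds to marking a fraction of order $n^{-1/2}$ of the arrows.

We use a similar picture on the lattice. The steps taken at the successive visits to a site are arrows, and the local time profiles are the paths that follow them. We mark the places where $F$ might overrule T\'oth's rule. The marks are independent and sparse, and the switching they cause is confined to small clusters around them.

Two things differ from \cite{NRS10}. First, the density of marks does not vanish. A path of length $n$ should meet about $\sqrt n$ marks at macroscopic $(1,2)$ points, so one cannot expect the two webs to stay close. Second, whether a marked arrow is switched depends on its neighbors on both sides, so the switched web has no evident Markov property. What survives is the scarcity of $(1,2)$ points in any one column. Shifting a path by $K$ in one column shifts it by only $K$ on average in every later column. We can therefore cut the dependence across a column at a logarithmic cost, and this restores the Markov property in the limit. The same scarcity gives tightness of the walk. We use the picture of marking and switching from \cite{NRS10} but none of its theorems.

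\subsection{Repulsion by the Next Edges}

Erschler, T\'oth and Werner \cite{ETW12} studied the walk that steps to the right with probability $e^{\Delta}/(e^{\Delta}+e^{-\Delta})$, where, at the site $x$,
\begin{equation}\label{etw}
\Delta=b\,[\ell(x-1)-\ell(x)]+a\,[\ell(x-2)-\ell(x+1)].
\end{equation}
They predicted convergence to the TSRM for $b>0$ and $-b/3<a<b$. The line $a=0$ is T\'oth's walk. Corollary \ref{coretw} proves the prediction for every $b>0$ and $|a|\le a_0(b)$. We do not obtain the whole predicted range. In particular we do not reach its boundary $a=b$, which is the original site repelling walk of \cite{APP83}. On the other hand, Theorem \ref{main} allows any range and nonlinear $F$, and it does not use an explicit stationary measure.

\subsection{Outline of the Paper}

Section \ref{sTSRM} recalls the TSRM. In Section \ref{sMark} we define the arrows and the marks and construct the switched web. Section \ref{sLines} describes the paths of that web, and Section \ref{sLimit} gives the scaling limit of the walk. The longer proofs are collected in Section \ref{sProofs}. Throughout, $C$ and $c$ are positive constants that depend only on $\beta$ and $r$, and distances in $\Z^2$ are taken in the maximum norm.

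\section{The True Self-Repelling Motion}\label{sTSRM}

The following is the only result on self-interacting processes that we use without proof.

\begin{teo}[\cite{TW98}]\label{TW}
The TSRM $\X$ is a continuous process with $\X_0=0$ and a jointly continuous occupation density $\Lo_t(y)$. For $z=(x,h)\in\R\times(0,\infty)$, the time $T(z)=\inf\{t:\Lo_t(x)\ge h\}$ is almost surely finite. Put $\Gamma_z=\Lo_{T(z)}$. For finitely many points $z_i=(x_i,h_i)$, the curves $(\Gamma_{z_i}(y))_{y\ge x_i}$ with $x_i\ge0$ are coalescing standard Brownian motions started from the $z_i$ and absorbed at height $0$. The curves $(\Gamma_{z_i}(y))_{y\le x_i}$ with $x_i\le0$ are the mirror image of an independent system of the same kind.
\end{teo}

We call these the {\it outward parts} of the curves. It follows directly from the definitions that
\begin{equation}\label{order}
\X_{T(z)}=x,\qquad T(z')\le T(z)\iff\Gamma_z(x')\ge h',\qquad T(z)=\mathrm{Leb}\{z':T(z')\le T(z)\}.
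\end{equation}
For $s<t$ the region between the graphs of $\Lo_s$ and $\Lo_t$ has nonempty interior. Hence the times $T(z)$ with $z$ rational are dense in $[0,\infty)$, and they determine $\X$.

\begin{lem}\label{between}
Let $z,z'$ be fixed, with $x'<0<x$. Almost surely there is a rational $q>0$ such that $T(0,q)$ lies strictly between $T(z)$ and $T(z')$.
\end{lem}

\begin{proof}
By (\ref{order}), $\{\Gamma_z(0)\ge q\}=\{\Gamma_{(0,q)}(x)<h\}$. The probability of this event is continuous in $q$ and tends to $1$ as $q\downarrow0$. So $\Gamma_z(0)$ has no atoms and is determined by outward parts on the right. Likewise $\Gamma_{z'}(0)$ is determined by outward parts on the left. The two numbers are thus independent and almost surely distinct. Take $q$ strictly between them.
\end{proof}

\section{The Marked Web of the Walk}\label{sMark}

\subsection{Frames and Arrows}

Let $(\omega_z)_{z\in\Z^2}$ be independent with $\P(\omega_z\ge s)=1/(1+e^s)$. Almost surely $|\omega_z|=O(\log|z|)$ as $|z|\to\infty$, and we consider only such $\omega$.

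\begin{defin}{\bf [Frames]}
A frame is a triple $(o,f,N)$ of integers with $N\ge1$. We call $o$ its origin and $f$ its floor, and we call $x$ interior if $|x-o|<N$. The walk of the frame starts at $o$ with all local times equal to $f$. Its successive visits to $x$ are labeled $(x,f),(x,f+1),\dots$, and the second coordinate is called the level. At a visit $z$ to an interior site it steps to the right if and only if
$$\omega_z\ge\beta g_0+F(g),$$
where gradients at sites that are not interior are replaced by $0$. At $o\pm N$ it steps back.
\end{defin}

For its first $N-r$ steps, the walk of the frame $(0,0,N)$ is a copy of $X$.

The {\it state} of a visit $(x,k)$ to an interior site is the pair $(u,w)=(\ell(x-1),\ell(x))$ at that moment, and we put $G(x,k)=w-u$. The {\it arrow} at $(x,k)$ consists of the state and the direction of the step. The next state in the column $x$ is $(u,w+2)$ after a right step and $(u+2,w)$ after a left step. For $x\ne o$ we have $u+w=2k+1$. A column $x\ne o$ is {\it even} if $w$ is even in it. This happens if $x>o$ and $f$ is even, or if $x<o$ and $f$ is odd. In an even column
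\begin{equation}\label{parity}
G(x,k)\equiv2k-1\pmod 4 .
\end{equation}

The arrows determine the profile as follows.

\begin{itemize}
\item[(R)] Suppose that the walk is to the left of an interior site $y$ and that $\ell(y-1)=h$. If $h=f$, then $\ell(y)=f$. Otherwise the last visit to $y$ is the unique one that has $u=h-1$ and a left step, and $\ell(y)$ is the value of $w$ at that visit. The mirror statement holds when the walk is to the right of $y$.
\end{itemize}

We say that a visit $z=(x,k)$ {\it reads} the preceding visit to $x$ and the latest visits to the other interior sites within distance $r$, when these exist. By (R), each nonzero $g_j$ with $j\ne0$ differs by $1$ from the value of $G$ at a visit that $z$ reads. The {\it view} $V(z)$ is the square of radius $(r+2)(1+\|g\|)$ about $z$. It contains all the visits that $z$ reads, and its range of levels contains all the local times that enter $g$.

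Large gradients occur only near large values of $\omega$.

\begin{lem}\label{grad}
There is a constant $C_1$ with the following property. Let $\e\le\beta/18$. If $z$ is a visit in any frame and $|G(z)|\ge3$, then some $z'\in\Z^2$ satisfies
$$\max\{|G(z)|,\,|z-z'|\}\le C_1|\omega_{z'}|.$$
\end{lem}

In particular $|G(x,k)|=O(\log k)$ as $k\to\infty$. So if a site of a frame is visited infinitely often, then so are its neighbors in the frame. Hence every interior column carries an arrow at every level $k\ge f$.

\subsection{The Marking Process}

We choose a large integer $B$ and then a small $\e_1\le\beta/18$, such that
$$(r+2)(2+\sqrt B)\le B,\qquad \e_1(2+\sqrt B)<\beta/2 .$$
From now on $\e\le\e_1$.

\begin{defin}{\bf [Marks]}
A point $z$ is marked if
$$C_1|\omega_z|>\sqrt B\quad\text{or}\quad\mathrm{dist}(\omega_z,\beta\Z)\le\e_1(2+\sqrt B).$$
A point $(x,k)$ is a reset if $|\omega_{x,k-i}|<\beta i/2$ for $1\le i\le\lceil\sqrt B\rceil$.
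\end{defin}

Marks of the first kind may create large gradients. At marks of the second kind, T\'oth's rule may be so close to a tie that $F$ switches the arrow. At a reset, a column forgets the switches made below it.

Tile $\Z^2$ by $B\times B$ blocks, with level $0$ at the bottom of a row of blocks. A block $Q$ is {\it bad} if it contains a mark, or if one of its columns fails to contain a reset together with the $\lceil\sqrt B\rceil$ points below that reset. The {\it halo} of a bad block $Q$ is the set of points within distance
$$C_2\max\{B,\ \max_{z\in Q}|\omega_z|\}$$
of $Q$. The constant $C_2\ge3$ does not depend on $B$ and is fixed in Subsection \ref{pLocal}. A point is {\it clean} if it lies in no halo. The {\it cluster} of $z$ is the union of $\{z\}$ and all halos that can be joined to $z$ by a chain of halos with gaps of at most $B$. None of these objects depends on $F$ or on the frame.

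\begin{lem}\label{cluster}
By taking $B$ large and then $\e_1$ small, the probability that a given point is not clean can be made arbitrarily small. For a fixed choice of this kind, the cluster of $z$ reaches distance $K$ from $z$ with probability at most $Ce^{-cK}$.
\end{lem}

At a clean point the arrow is the same as for $F=0$. Inside a cluster the arrows interact, and the walk may leave the cluster and return many times before they are all decided. The outcome is nevertheless determined locally.

\begin{prop}\label{local}
Let $\omega$ and $\omega'$ agree on the square $U$ of radius $K$ about $z$, and suppose that for both of them the cluster of $z$ stays within distance $K-4B$ of $z$. Take one frame driven by $\omega$ and one driven by $\omega'$, with the same $F$. Assume that in both frames all columns meeting $U$ are interior and even. Assume also that either $U$ lies strictly above both floors, or both floors are $0$ and $z$ has nonnegative level. Then the two frames have the same arrow at $z$.
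\end{prop}

\subsection{The Switched Web}

By Lemma \ref{cluster} and Proposition \ref{local}, each arrow of the frame $(-j,-2j,2j)$ is eventually constant as $j\to\infty$. We call the limit the {\it plane web}. In the same way the frames $(-j,0,2j)$ define the {\it half-plane web}.

In an even column $x$ we define two maps, following (R). For even $h$, the {\it forward map} gives the value of $w$ at the left arrow with $u=h-1$. For odd $h$, the {\it backward map} gives the value of $u$ at the right arrow with $w=h-1$. When the floor is $0$, the forward map sends $0$ to $0$. We write $\Phi_x$ and $\hat\Phi_x$ for the two maps of the plane web, and $\Phi^+_x$ for the forward map of the half-plane web. The forward {\it line} from height $h$ on the edge $x$ is
$$\Lambda_{x,h}(y)=\Phi_y\circ\cdots\circ\Phi_{x+1}(h),\qquad y\ge x .$$
Backward lines, half-plane lines $\Lambda^+$ and the lines of a frame are defined in the same way. Put $S_m=\Lambda_{0,0}(m)$.

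\begin{prop}\label{web}
The following statements hold uniformly in $F$.
\begin{itemize}
\item[(a)] The maps are nondecreasing. The family $\Phi$ commutes with translations of $\omega$ by $\Z\times2\Z$, and $\Phi^+$ commutes with horizontal translations. For both, the increment at $(x,h)$ exceeds $K$ in absolute value with probability at most $Ce^{-cK}$.
\item[(b)] Outside an event of probability $Ce^{-cK}$, the increment $\Phi_x(h)-h$ equals a function of $\omega$ on the square of radius $K$ about $(x,h)$. The same is true for $\Phi^+$. These functions take even values and commute with the translations in (a).
\item[(c)] $\P(\Phi^+_x(h)\ne\Phi_x(h))\le Ce^{-ch}$. For $K<x<N-K$, the forward map of the frame $(0,0,N)$ agrees with $\Phi^+_x$ at $h$ outside an event of probability $Ce^{-cK}$. If also $h>K$, its forward and backward maps agree in this sense with $\Phi_x$ and $\hat\Phi_x$.
\item[(d)] The backward lines of the plane web, reflected in space and raised by $1$, have the law of its forward lines. The law of $S_m$ is symmetric.
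\item[(e)] As $\e\to0$, the probability that $\Phi_x(h)$ or $\Phi^+_x(h)$ differs from its value for $F=0$ tends to $0$.
\end{itemize}
\end{prop}

\section{The Lines of the Switched Web}\label{sLines}

The three propositions of this section hold for $\e\le\e_0$, where $\e_0=\e_0(\beta,r)>0$. The first is the analogue of the fact that a switched Brownian web is a Brownian web. Here the switching may change the diffusion constant.

\begin{prop}\label{BM}
There is $\s=\s(F)\in[c,C]$ with the following property. Suppose that $x_i^n/n\to x_i$ and $h^n_i/(\s\sqrt n)\to h_i$ for $i=1,\dots,k$, with $h_i^n$ even. Then the curves
$$y\mapsto\Lambda_{x^n_i,h^n_i}(\lfloor ny\rfloor)/(\s\sqrt n)$$
converge jointly in law, locally uniformly, to coalescing standard Brownian motions started from the points $(x_i,h_i)$. This remains true if $F$ depends on $n$.
\end{prop}

Two lines that are macroscopically equal could still be distinct, and the walk would then make a long trip in a very short time. The next estimate is needed to rule this out.

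\begin{prop}\label{coal}
Two forward lines of the plane web that start on the same edge at distance $d$ are still distinct after $m$ columns with probability at most $Cd/\sqrt m$. The same holds for backward lines.
\end{prop}

For a similar reason, we need to know that a line which comes near the floor is actually absorbed.

\begin{prop}\label{absorb}
Fix $F$, and take starting points as in Proposition \ref{BM} with all $h_i>0$. The rescaled half-plane lines converge to coalescing Brownian motions absorbed at $0$, jointly with their absorption columns divided by $n$.
\end{prop}

\section{The Scaling Limit of the Walk}\label{sLimit}

\begin{teo}\label{main}
For every $\beta>0$ and $r\ge1$ there is $\e_0>0$ such that the following holds. If $F$ satisfies (\ref{ass}) with $\e\le\e_0$, then there is $\s\in(0,\infty)$ such that the walk (\ref{rule}) satisfies
$$\big(n^{-1}X_{\lfloor\s n^{3/2}t\rfloor}\big)_{t\ge0}\ \Longrightarrow\ (\X_t)_{t\ge0}\qquad(n\to\infty)$$
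for the topology of locally uniform convergence.
\end{teo}

In particular $t^{-2/3}X_t$ converges in law to $\s^{-2/3}\X_1$. The density of $\X_1$ was computed in \cite{DT13}. Taking $\beta=2b$ and $F(g)=2a(g_{-1}+g_0+g_1)$ gives the following.

\begin{cor}\label{coretw}
For every $b>0$ there is $a_0>0$ such that the walk (\ref{etw}) converges to the TSRM whenever $|a|\le a_0$.
\end{cor}

As in \cite{TW98,NR06}, we recover the path from the order in which it fills the half-plane. We work with the walk of the frame $(0,0,n^2)$, which agrees with $X$ on the time scale $n^{3/2}$. For $z=(x,h)$ put
$$T_n(z)=\inf\{t:\ell_t(\lfloor nx\rfloor)\ge\s h\sqrt n\}.$$
The theorem is deduced from the next two propositions.

\begin{prop}\label{times}
The finite dimensional distributions of $T_n/(\s n^{3/2})$ converge to those of $T$.
\end{prop}

\begin{prop}\label{cross}
Fix $x\ne0$, $0<\delta<|x|$ and $R<\infty$. Let $E_n(\theta)$ be the event that, for some integer $0\le j\le R/\theta$, the walk visits both $\lfloor n(x-\delta)\rfloor$ and $\lfloor n(x+\delta)\rfloor$ at times $t$ with
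$$j\theta\le\ell_t(\lfloor nx\rfloor)/(\s\sqrt n)\le(j+2)\theta .$$
Then $\lim_{\theta\downarrow0}\limsup_{n\to\infty}\P(E_n(\theta))=0$.
\end{prop}

On $E_n(\theta)$, a long forward line and a long backward line nearly touch above the site $\lfloor nx\rfloor$. So Proposition \ref{cross} is the lattice version of the statement that a fixed column contains no $(1,2)$ point.

\section{Proofs}\label{sProofs}

Subsections \ref{pGrad}--\ref{pWeb} construct the switched web. Subsection \ref{pRestart} explains how to restart a line, and Subsections \ref{pBM}--\ref{pAbs} use this to prove the results of Section \ref{sLines}. The last two subsections return to the walk.

\subsection{Gradients and Clusters}\label{pGrad}

Call a step {\it outward} if it increases $|G|$ in its column. Every column starts with $|G|\le1$. So if $|G(x,k)|\ge3$, there is a last level $j<k$ with an outward step, and after it $|G|$ decreases by $2$ at each level up to $k$. Put $m=|G(x,j+1)|$ and let $g$ be the vector seen at $(x,j)$. Then
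\begin{equation}\label{out}
m=|G(x,k)|+2(k-j-1)\ge2(k-j)+1,\qquad|\omega_{x,j}|+|F(g)|\ge\beta(m-2).
\end{equation}

\begin{proof}[Proof of Lemma \ref{grad}]
Apply (\ref{out}) at $z=(x,k)$. If $|\omega_{x,j}|\ge\beta m/6$, stop at $z'=(x,j)$. Otherwise $|F(g)|\ge\beta m/6$, because $m-2\ge m/3$. By (\ref{ass}) this gives $\|g\|\ge3m-1\ge2m+2$. Since $|g_0|=m-2$, the maximum is attained at another site. Hence $(x,j)$ reads an earlier visit $z_1$ with
$$|G(z_1)|\ge\|g\|-1\ge2m,\qquad|z_1-z|\le C|G(z_1)| .$$
Repeat the argument from $z_1$. Time decreases, so the procedure stops. The successive values of $m$ at least double, so the total distance traveled is at most $C$ times the last value $m^*$. Finally $|G(z)|\le m^*\le6|\omega_{z'}|/\beta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cluster}]
A point is a reset with probability at least $p=\prod_{i\ge1}\P(|\omega_0|<\beta i/2)>0$. Using disjoint windows in each column, we see that a block is bad with probability at most
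$$2B^2e^{-\sqrt B/C_1}+CB^2\e_1(2+\sqrt B)+B(1-p)^{\lfloor B/(2+\sqrt B)\rfloor}.$$
Put $J(Q)=\lceil\max\{1,\max_{z\in Q}|\omega_z|/B\}\rceil$ if $Q$ is bad, and $J(Q)=0$ otherwise. These variables are independent. For any $\gamma>0$, we have $\P(J\ge j)\le\gamma^j$ for all $j\ge1$ once $B$ is large and $\e_1$ is small.

Consider chains from $z$ made of distinct bad blocks with prescribed values $j_1,\dots,j_m$ of $J$. The number of possible locations of such a chain is at most $\prod_iCj_i^4$, with $C$ independent of $B$. So the expected sum over all chains of $e^{j_1+\dots+j_m}$ is at most
$$\sum_{m\ge1}\Big(\sum_{j\ge1}Cj^4e^j\gamma^j\Big)^m=O(\gamma).$$
If $z$ is not clean there is a chain. If its cluster reaches distance $K$, there is a chain with $\sum_ij_i\ge cK/B$. Both claims follow from Markov's inequality.
\end{proof}

\subsection{Locality of the Switching (Proof of Proposition \ref{local})}\label{pLocal}

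The argument combines disagreement percolation \cite{BM94} with a first discrepancy argument of the kind used for stacks of instructions \cite{DF91}.

{\bf [Views]}
Suppose that $\|g\|>\sqrt B+1$ at a visit $z_1$. Then $V(z_1)$ contains a visit $z_2$ with $|G(z_2)|\ge\|g\|-1>\sqrt B$. Lemma \ref{grad} gives a marked point $z'$ such that $V(z_1)$ lies within distance $C|\omega_{z'}|$ of $z'$. We take $C_2=C+3$. Then, in every frame, one of the following holds at each visit $z_1$.
\begin{itemize}
\item[(V1)] $\|g\|\le\sqrt B+1$, and so $V(z_1)$ has radius at most $B$.
\item[(V2)] A single halo contains all points within distance $3B$ of $V(z_1)$.
\end{itemize}

{\bf [Clean points]}
Let $z_0$ be a clean point in an even interior column $x$. Suppose first that its block and the block below lie above the floor. Neither block is bad, and (V1) holds at all their visits. So $|F(g)|\le\e_1(2+\sqrt B)<\beta/2$ there. As there are no marks, each of these steps is to the right if and only if $\omega\ge\beta G$, just as for $F=0$.

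Let $(x,k)$ be a reset whose window lies in the lower block. Suppose that $|G(x,k)|\ge3$. The last outward step is at some level $k-i$ in the window, since otherwise $|G|$ would exceed $\sqrt B+1$ at the bottom of the window. Then (\ref{out}) gives $|\omega_{x,k-i}|+|F(g)|\ge\beta i$, contrary to the definition of a reset. Hence $|G(x,k)|=1$, and (\ref{parity}) determines the sign.

The arrow at $z_0$ is therefore a function of $\omega$ on the two blocks, and this function depends neither on the frame nor on $F$. If the floor is $0$ and $z_0$ is in the bottom row of blocks, the column starts from $G(x,0)=-1$ and follows T\'oth's rule up to $z_0$. Its arrow is then the same for all such frames and all $F$.

{\bf [Inside a cluster]}
The blocks whose halos form the cluster of $z$ lie in $U$, for both environments. So the cluster is the same set $D$ for $\omega$ and $\omega'$. Let $D'$ be the set of points outside $D$ and within distance $B$ of it. These points are clean for both environments, so the two frames agree on $D'$. By (V1) and (V2), the view of any visit in $D$ lies in $D\cup D'\subset U$.

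Suppose that the arrows differ somewhere in $D$. Among such points let $z_1=(x,k)$ be the one that the first walk visits first. Every visit read by $z_1$ in the first frame is earlier and lies in $D\cup D'$, so it carries the same arrow in the second frame. In particular the state at $z_1$ is the same in both. This includes the case where $k=0$ is the common floor.

We show by induction on $j=0,\dots,r$ that $\ell(x+j)$ is the same in both frames at the visit $z_1$. Let $j\ge1$ and let $h$ be the common value of $\ell(x+j-1)$. If both floors are $0$ and $h=0$, then $\ell(x+j)=0$ in both frames. In all other cases $h$ exceeds both floors, because $V(z_1)\subset U$. By (R), the first frame then reads a left arrow in the column $x+j$ with some state $(h-1,w)$. The second frame contains the same arrow. By the uniqueness in (R), $\ell(x+j)=w$ in both frames.

The same argument applies on the left. So both walks see the same $g$ at $z_1$, and they use the same $\omega_{z_1}$. They make the same step, which is a contradiction. \qed

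\subsection{Proof of Proposition \ref{web}}\label{pWeb}

Lemma \ref{grad} passes to the limiting webs. So $u$ and $w$ tend to $\pm\infty$ with the level in the plane web, and the maps are well defined. They are nondecreasing because $u$ and $w$ are nondecreasing in the level. By Proposition \ref{local}, every sequence of frames whose even interior columns exhaust $\Z$ and whose floors tend to $-\infty$ gives the same plane web. The analogous statement holds for the half-plane web. This proves the translation covariance.

An increment $d=\Phi_x(h)-h$ equals $G(x,k)-1$ at a level with $|k-h|\le|d|+1$. If $|d|>K\ge4$, Lemma \ref{grad} gives $z'$ with $|\omega_{z'}|\ge cK$ and $|z'-(x,h)|\le C|\omega_{z'}|$. A union bound proves (a). The same bound holds in the half-plane and in frames.

When $|d|<K/2-1$, the increment is determined by the arrows within distance $K/2$ of $(x,h)$. So Proposition \ref{local} and Lemma \ref{cluster} give (c). They also show that resampling $\omega$ outside the square of radius $K$ changes the increment with probability at most $Ce^{-cK}$. For the function in (b), take the most likely value of the increment given $\omega$ on the square, and the smallest one in case of a tie. Its error probability is at most that of the resampled copy.

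Statement (e) holds because the arrows at clean points do not depend on $F$, the webs do not depend on $B$, and the first claim of Lemma \ref{cluster} applies.

For (d), reflect a frame in space, raise its floor and all its local times by $1$, and drive it by $\omega'_{x,k}=-\omega_{-x,k-1}$. By (\ref{ass}), the new walk is almost surely the mirror image of the old one. A state $(u,w)$ becomes $(w+1,u+1)$, so even columns stay even, and backward maps become forward maps. Since $\omega'$ has the law of $\omega$, the first claim follows.

For even $h$ and odd $j$ we have $\Phi_x(h)>j$ if and only if $\hat\Phi_x(j)<h$, since both say that $w$ passes $j$ before $u$ passes $h$. This relation is preserved under composition. With $\hat\Psi=\hat\Phi_1\circ\cdots\circ\hat\Phi_m$, we obtain for all odd $j$
$$\P(S_m>j)=\P(\hat\Psi(j)-j<-j)=\P(S_m<-j).$$
So $S_m$ is symmetric. \qed

\subsection{Restarting a Line}\label{pRestart}

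For a large $n$ put $K=2\lceil\log^2n\rceil$. An event is {\it negligible} if its probability is $O(n^{-q})$ for every $q$, uniformly in $F$. Take the local functions of Proposition \ref{web}(b) and replace them by $0$ where they exceed $K$ in absolute value. Using them as increments gives {\it approximate lines} $\tilde\Lambda$ and $\tilde\Lambda^+$.

Let $\G_n$ be the event that, for $|x|,|h|\le n^4$, the approximate increments equal the true ones and $\Phi_x^+(h)=\Phi_x(h)$ whenever $h\ge K$. Its complement is negligible. All lines below start within distance $O(n^3)$ of the origin and run for $O(n^3)$ columns. On $\G_n$ they coincide with the approximate lines and move by at most $K$ per column. Also, by Proposition \ref{web}(a),
$$\P\big(\max_{y\le m}|S_y|>mt\big)\le Cm^2te^{-ct}\qquad(t\ge1).$$
So a negligible event contributes $O(n^{-q})$ to each moment that we compute.

Let $\F_y$ be generated by the columns of $\omega$ up to $y$. We let a line branch at one column and keep the two extreme branches, as one does with the leftmost and rightmost paths of the net \cite{SS08,NRS10}.

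\begin{lem}\label{restart}
For $y\ge x$ put
$$H=\tilde\Lambda_{x,h}(y),\qquad\Lambda^\uparrow=\tilde\Lambda_{y+2K,\,H+2K^2},\qquad\Lambda^\downarrow=\tilde\Lambda_{y+2K,\,H-2K^2}.$$
\begin{itemize}
\item[(i)] All approximate lines up to the column $y$ are $\F_{y+K}$-measurable. The displacements of $\Lambda^\uparrow$ and $\Lambda^\downarrow$ are independent of $\F_{y+K}$, and each has the law of $\tilde\Lambda_{0,0}$.
\item[(ii)] On $\G_n$ we have $\Lambda^\downarrow\le\Lambda_{x,h}\le\Lambda^\uparrow$ from the column $y+2K$ on.
\item[(iii)] $\E|\Lambda^\uparrow(y')-\Lambda^\downarrow(y')|\le4K^2+o(1)$ for every later column $y'$.
\end{itemize}
\end{lem}

\begin{proof}
The two new lines use only the columns beyond $y+K$, so (i) follows from translation covariance. On $\G_n$ the old line moves by at most $2K^2$ in $2K$ columns, so (ii) follows from monotonicity. By (i) the difference in (iii) has mean $4K^2$, and by (ii) it is nonnegative on $\G_n$.
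\end{proof}

The same proof has two variants. A pair of lines can be enclosed between the lower branch of one and the upper branch of the other. In the half-plane, if $y+K$ is a stopping time and $H$ is at most a given even number $h'$, the line is dominated on $\G_n$ by an approximate half-plane line from height $h'+2K^2$ that is independent of $\F_{y+K}$.

\subsection{Proof of Proposition \ref{BM}}\label{pBM}

{\bf [Moments]}
Let $m=m_1+m_2$ and let $\Sigma$ be the sum of independent copies of $S_{m_1}$ and $S_{m_2}$. Apply Lemma \ref{restart} with $n=m$ and $y=m_1$. Let $\Sigma^\uparrow$ be $H$ plus the displacement of $\Lambda^\uparrow$ over $m_2$ columns, and define $\Sigma^\downarrow$ likewise. Both have the law of $\Sigma$ up to a negligible event, and on $\G_n$
$$\Sigma^\downarrow-4K^2\le S_m\le\Sigma^\uparrow+4K^2 .$$
Both $S_m$ and $\Sigma$ are symmetric. Comparing positive parts, we get
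\begin{equation}\label{add}
\big|\,\|S_m\|_q-\|\Sigma\|_q\,\big|\le C\log^4m,\qquad q=2,4 .
\end{equation}
Put $\s_j=2^{-j/2}\|S_{2^j}\|_2$ and $\mu_j=2^{-j/2}\|S_{2^j}\|_4$. With $\eta_j=C(j+1)^42^{-j/2}$, (\ref{add}) gives
$$|\s_{j+1}-\s_j|\le\eta_j,\qquad\mu_{j+1}\le\big(\tfrac12\mu_j^4+\tfrac32\s_j^4\big)^{1/4}+\eta_j .$$
So $\s_j$ converges to a limit $\s\le C$, uniformly in $F$, and $\mu_j\le C$. Splitting $m$ into powers of two and using (\ref{add}) again gives $\|S_m\|_4\le C\sqrt m$ for all $m$.

{\bf [Positivity of $\s$]}
When $F=0$ the columns are independent, and in each of them both directions have positive probability at every level. So for each even $d>0$ we have $\Phi_1(d)=\Phi_1(0)$ with positive probability. In particular the increments are not constant, and $\s_j$ equals a number $\s^0>0$ for all $j$. Choose $j_0$ with $\sum_{j\ge j_0}\eta_j<\s^0/4$. By Proposition \ref{web}(a) and (e), $\s_{j_0}>3\s^0/4$ for small $\e$. Then $\s\ge\s^0/2$.

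{\bf [Tightness]}
By Lemma \ref{restart}, an increment of a line over $m$ columns has $L^4$ norm at most $C\sqrt m+CK^2$. So Kolmogorov's criterion applies on a grid of mesh $K^4$. On $\G_n$ a line moves by at most $K^5$ between grid points. The rescaled lines are therefore tight, with continuous limits. Let $(Y_1,\dots,Y_k)$ be a subsequential limit.

{\bf [Identification]}
Restart the lines at $y=\lfloor ns\rfloor$. By Lemma \ref{restart}(ii), (iii) and tightness, each line is within $o(\sqrt n)$ of its upper branch, locally uniformly and in probability. By Lemma \ref{restart}(i), $Y_i(t)-Y_i(s)$ is then independent of the joint past up to $s$. Its law is symmetric and depends only on $t-s$. So each $Y_i$ is a Brownian motion without drift in the joint filtration. Along a further subsequence, $2^{j(n)}/n\to t\in[1,2]$ for suitable $j(n)$. The convergence of $\s_j$ and the fourth moment bound show that the variance over the time $t$ is $t$.

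Lines do not cross, so the continuous martingale $Y_i-Y_j$ never takes both signs. It therefore stays at $0$ once it gets there.

Suppose that two lines are more than $3\theta\s\sqrt n$ apart at the column $y$. Stop each of their upper branches when it has moved by $\theta\s\sqrt n$. The stopped branches use disjoint horizontal strips of $\omega$, so they are independent given $\F_{y+K}$. Hence, on $\{|Y_i(s)-Y_j(s)|>3\theta\}$, the bracket $\langle Y_i,Y_j\rangle$ is constant from time $s$ until one of the two has moved by $\theta$. Letting $s$ and $\theta$ run through the rationals, we see that it is constant until they meet. By L\'evy's characterization, the $Y_i$ are coalescing Brownian motions.

All the estimates were uniform in $F$, so $F$ may depend on $n$. \qed

\subsection{Coalescence (Proof of Proposition \ref{coal})}\label{pCoal}

Put $D_m=\Lambda_{0,2}(m)-\Lambda_{0,0}(m)$ and $\pi(m)=\P(D_m>0)$. Then $D_m\ge0$ and $\E D_m=2$. Two lines at distance $d$ are distinct after $m$ columns with probability at most $d\,\pi(m)/2$. In view of Proposition \ref{web}(d), it suffices to prove $\pi(m)\le A/\sqrt m$ for some constant $A$.

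{\bf [The case $F=0$]}
Here $D$ is a Markov chain and a nonnegative martingale, and the bound is standard; compare \cite{CFD09}. We recall an argument. From each $d>0$ the chain moves with positive probability, since it can jump to $0$. As $d\to\infty$ the two increments become independent, by Proposition \ref{web}(b). So the chain moves with probability at least $c$ from every $d>0$.

For $M\ge4$, let $\chi(d)=d^2$ for $d\le2M$ and $\chi(d)=4Md-4M^2$ otherwise. Then $\chi(D)$ is a submartingale, and its drift is at least $c$ before the exit time $\tau$ from $(0,M)$. Hence $c\,\E(\tau\wedge m)\le\E\chi(D_m)\le8M$. The chain reaches $[M,\infty)$ with probability at most $2/M$. Thus $\pi(m)\le2/M+8M/(cm)$. Taking $M=4\sqrt m$ gives $\pi(m)\le A_0/\sqrt m$.

{\bf [Induction on the scale]}
Let $n=\lfloor m/4\rfloor$ and $\theta,\theta'>0$. By Markov's inequality, $\P(D_n>\theta\sqrt n)\le2/(\theta\sqrt n)$. The event $\{0<D_n\le\theta\sqrt n\}$ has probability at most $\pi(n)$. On this event, enclose the pair between two restarted lines at distance at most $2\theta\sqrt n$, and run these for $n$ columns. By Proposition \ref{BM}, they end more than $\theta'\sqrt n$ apart with probability at most $C_3\theta+o(1)$. Here $C_3$ depends only on $\s^0$, and for fixed $\theta,\theta'$ the error is uniform in $F$.

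If they end closer than that, restart again, at distance at most $2\theta'\sqrt n$. The new pair is distinct after $n$ more columns with probability at most $\theta'\sqrt n\,\pi(n)+o(1)$. We have used $3n+4K\le m$ columns. So
$$\pi(m)\le\frac{2}{\theta\sqrt n}+\pi(n)\Big(C_3\theta+\theta'\sqrt n\,\pi(n)+o(1)\Big)+O(n^{-1}).$$
Choose $\theta=1/(10C_3)$, then $A=\max\{2A_0,20/\theta\}$, then $\theta'=1/(10A)$. If $\pi(n)\le A/\sqrt n$, the right side is at most $(0.3+o(1))A/\sqrt n$. This is at most $A/\sqrt m$ for $m\ge m_0$, where $m_0$ does not depend on $F$. By Proposition \ref{web}(e), the bound $\pi(m)\le2A_0/\sqrt m$ holds for all $m<m_0$ if $\e$ is small. Induction completes the proof. \qed

\subsection{Absorption (Proof of Proposition \ref{absorb})}\label{pAbs}

For even $W$ put $\alpha(W)=\P(\Lambda^+_{0,W}(W^3)>0)$. We first show that $\alpha(W)\to0$.

{\bf [The case $F=0$]}
This is contained in \cite{T95}, and we give a short argument. The line is a Markov chain. By Proposition \ref{web}(a) and (c), its increments have exponential tails, mean $O(e^{-ch})$ at height $h$, and variance tending to $(\s^0)^2$. By Taylor's formula there is $h_0$ such that
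$$\E[\Phi^+_1(h)^{4/5}]\le h^{4/5}-c\,h^{-6/5}\qquad(h>h_0).$$
So the chain started at $W$ leaves $(h_0,W^{1.1})$ after a time of mean $O(W^{2.12})$, and it leaves at the top with probability $O(W^{-0.08})$. The same inequality shows that it returns to $[0,h_0]$ almost surely from every height. From there it is absorbed in one step with probability at least $c$. So the remaining time to absorption is tight, and $\alpha(W)\to0$.

{\bf [Induction on the scale]}
Take $n=W$ and put $W'=K+2K^2$. On $\G_n$ the half-plane line from $W$ agrees with the plane line until its height is at most $K$. By Proposition \ref{BM}, this happens within $W^3/4$ columns with probability $1-o(1)$, uniformly in $F$. Restart at the first column where the approximate line has height at most $K$. The line is then dominated by a fresh line from height $W'$, which is absorbed within $W'^3$ columns with probability $1-\alpha(W')-o(1)$.

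If this attempt fails, then after $2K$ further columns the height is at most $W'+K(W'^3+2K)\le W$. We restart from height $W$ and make a second, independent attempt. The two attempts use fewer than $W^3$ columns. Hence
\begin{equation}\label{square}
\alpha(W)\le\alpha(W')^2+o(1)
\end{equation}
uniformly in $F$. Note that $W'$ is nondecreasing in $W$ and tends to infinity.

Choose $W_0$ so large that for $W\ge W_0$ we have $W'<W$ and the error in (\ref{square}) is at most $1/4$, and so that $\alpha\le1/4$ on $[W_0',\infty)$ when $F=0$. By Proposition \ref{web}(e), $\alpha\le1/2$ on $[W_0',W_0]$ for small $\e$. Then (\ref{square}) gives $\alpha\le1/2$ on $[W_0',\infty)$. It also gives $\limsup\alpha\le(\limsup\alpha)^2$. So $\alpha(W)\to0$. This is the last restriction on $\e_0$.

{\bf [Conclusion]}
Return to the scale $n$ of the proposition. On $\G_n$, each half-plane line agrees with the plane line until its height is at most $K$. A Brownian motion goes below $0$ immediately after hitting it, so this column, divided by $n$, converges to the Brownian hitting time of $0$. Restart there. Since $\alpha(K+2K^2)\to0$, the line is absorbed within $O(K^6)$ further columns with probability tending to $1$, and meanwhile its height is $O(K^7)$. The claim now follows from Proposition \ref{BM}. \qed

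\subsection{Proof of Proposition \ref{times}}\label{pTimes}

{\bf [Outward profiles]}
By Lemma \ref{grad}, outside a negligible event all gradients in the frame $(0,0,n^2)$ at levels up to $n^4$ are at most $K$ in absolute value. Let $z=(x,h)$ with $x\ge0$, and put $e=\lfloor nx\rfloor$. At time $T_n(z)$ the walk is at an endpoint of the edge $e$, and $\ell(e+K)=\s h\sqrt n+O(K^2)$. By (R), the profile beyond the edge $e+K$ is a forward line of the frame. By Proposition \ref{web}(c), it is enclosed on the scale $n$ between two half-plane lines from deterministic heights $\s h\sqrt n\pm O(K^2)$. The corresponding approximate lines use only positive columns.

By symmetry the mirror statement holds for $x\le0$, with approximate lines that use only negative columns. So Proposition \ref{absorb} and Theorem \ref{TW} give the following. For finitely many points $z_i$, the outward parts of the rescaled profiles at the times $T_n(z_i)$ converge jointly to those of the $\Gamma_{z_i}$, together with the endpoints of their supports.

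{\bf [Order]}
Let $0\le x<x'$ or $x'<x\le0$. Then $T_n(z')\le T_n(z)$ if and only if the rescaled outward profile at time $T_n(z)$ is at least $h'$ at $x'$. Since $\Gamma_z(x')\ne h'$ almost surely, the indicators of these events converge jointly to their analogues for $T$.

If $x$ and $x'$ have opposite signs, Lemma \ref{between} shows that, with probability arbitrarily close to $1$, their order follows by transitivity from comparisons with a fixed finite set of points $(0,q)$. So the indicators of $\{T_n(z')\le T_n(z)\}$ converge jointly for any finite family of pairs with $x\ne x'$.

{\bf [Area]}
For each $t\ge1$, the set $\{z':T_n(z')=t\}$ is a rectangle of area $1/(\s n^{3/2})$. Therefore
$$T_n(z)/(\s n^{3/2})=\mathrm{Leb}\{z':T_n(z')\le T_n(z)\}.$$
Restrict $z'$ to the box $[-R,R]\times(0,R]$. The joint moments of the restricted areas are integrals of probabilities of order relations. They converge by dominated convergence, and so the restricted areas converge jointly in law.

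It remains to remove the restriction. For large $q$, the probability of $T_n(z)\le T_n(0,q)$ is close to $1$ for all large $n$. The profile at time $T_n(0,q)$ consists of two outward parts, so for large $R$ it lies in the box with probability close to $1$. On these events the restriction changes nothing. The same is true for $T$, and (\ref{order}) completes the proof. \qed

\subsection{Crossings and Tightness}\label{pCross}

\begin{proof}[Proof of Proposition \ref{cross}]
We treat $x>0$; the other case is the mirror image. Put $e=\lfloor nx\rfloor$ and measure heights in units of $\s\sqrt n$. Fix a small $\theta_1>0$ and let $\theta<\theta_1$.

If the event occurs with $j\theta\le\theta_1$, then the forward line of the frame from height $4\theta_1$ on the edge $e$ is not absorbed within $\delta n/2$ columns. By Propositions \ref{web}(c) and \ref{absorb}, the limiting probability of this is $O(\theta_1/\sqrt\delta)$.

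Now let $j\theta>\theta_1$. Take the two forward lines and the two backward lines of the frame that start on the edge $e$ just below $j\theta$ and just above $(j+2)\theta$. By (R), the forward lines are the profiles to the right of $e$ before and after an excursion that reaches $\lfloor n(x+\delta)\rfloor$. So they stay distinct for $\delta n/2$ columns. For the same reason, so do the backward lines.

Choose $\delta'<\delta/2$ so small that, with limiting probability at least $1-\theta_1$, the forward and backward plane lines from height $\theta_1/2$ on the edge $e$ stay above $\theta_1/4$ for $\delta'n$ columns. On this event, by monotonicity and Proposition \ref{web}(c), the four lines agree with plane lines for $\delta'n$ columns, for all the relevant $j$ and outside a negligible event.

Enclose the forward pair between approximate lines that start on the edge $e+K$, at deterministic heights that are further apart by $O(K^2)$ lattice units. Do the mirror construction for the backward pair. The first pair now uses only columns greater than $e$, and the second only columns up to $e$, so they are independent. By Proposition \ref{coal}, both stay distinct with probability at most $C\theta^2/\delta'+o(1)$. There are at most $R/\theta+1$ values of $j$. Hence
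$$\limsup_{n\to\infty}\P(E_n(\theta))\le C\theta_1/\sqrt\delta+\theta_1+C(R+1)\theta/\delta' .$$
Let $\theta\to0$ and then $\theta_1\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $X^n_t=n^{-1}X_{\lfloor\s n^{3/2}t\rfloor}$, and fix $t_0,\delta>0$. Since $T(0,q)\to\infty$ as $q\to\infty$, Subsection \ref{pTimes} shows that, for large $R$ and with probability close to $1$, the rescaled profile stays in $[-R,R]\times[0,R]$ up to time $t_0$.

On this event, any time interval in $[0,t_0]$ on which $X^n$ moves by more than $10\delta$ contains a crossing of $[x-\delta,x+\delta]$ for some $x\in\delta\Z$ with $2\delta\le|x|\le R$. There are finitely many such $x$. Choose $\theta$ so small that, with probability close to $1$, $E_n(\theta)$ fails for all of them. Then every such crossing contains both $T_n(x,(j+1)\theta)$ and $T_n(x,(j+2)\theta)$ for some $0\le j\le R/\theta$.

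By Proposition \ref{times}, the rescaled differences of these finitely many pairs of times converge in law. The limits are strictly positive, because $\Lo$ is continuous. So for small $\eta>0$ and all large $n$, with probability close to $1$, the path $X^n$ moves by at most $10\delta$ in every subinterval of $[0,t_0]$ of length $\eta$. Thus $(X^n)$ is tight and its limit points are continuous.

Take a joint subsequential limit $(Y,T)$ of $X^n$ and the times $T_n(z)/(\s n^{3/2})$ with $z$ rational. At time $T_n(z)$ the walk is within distance $1$ of $nx$, so $Y_{T(z)}=x$. These times are dense, and $\X$ satisfies the same relation by (\ref{order}). Hence $Y$ has the law of $\X$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APP83} D.~J. Amit, G. Parisi and L. Peliti. Asymptotic behavior of the ``true'' self-avoiding walk. {\it Phys. Rev. B} {\bf 27} (1983), 1635--1645.

\bibitem{BM94} J. van den Berg and C. Maes. Disagreement percolation in the study of Markov fields. {\it Ann. Probab.} {\bf 22} (1994), 749--763.

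\bibitem{CFD09} C.~F. Coletti, L.~R.~G. Fontes and E.~S. Dias. Scaling limit for a drainage network model. {\it J. Appl. Probab.} {\bf 46} (2009), 1184--1197.

\bibitem{DF91} P. Diaconis and W. Fulton. A growth model, a game, an algebra, Lagrange inversion, and characteristic classes. {\it Rend. Sem. Mat. Univ. Politec. Torino} {\bf 49} (1991), 95--119.

\bibitem{DT13} L. Dumaz and B. T\'oth. Marginal densities of the ``true'' self-repelling motion. {\it Stochastic Process. Appl.} {\bf 123} (2013), 1454--1471.

\bibitem{ETW12} A. Erschler, B. T\'oth and W. Werner. Some locally self-interacting walks on the integers. In {\it Probability in Complex Physical Systems}, Springer Proc. Math. {\bf 11} (2012), 313--338.

\bibitem{KP25} E. Kosygina and J. Peterson. Convergence of rescaled ``true'' self-avoiding walks to the T\'oth--Werner ``true'' self-repelling motion. arXiv preprint, 2025.

\bibitem{NR06} C.~M. Newman and K. Ravishankar. Convergence of the T\'oth lattice filling curve to the T\'oth--Werner plane filling curve. {\it ALEA} {\bf 1} (2006), 333--346.

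\bibitem{NRS10} C.~M. Newman, K. Ravishankar and E. Schertzer. Marking $(1,2)$ points of the Brownian web and applications. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 46} (2010), 537--574.

\bibitem{SS08} R. Sun and J.~M. Swart. The Brownian net. {\it Ann. Probab.} {\bf 36} (2008), 1153--1208.

\bibitem{TTV12} P. Tarr\`es, B. T\'oth and B. Valk\'o. Diffusivity bounds for 1D Brownian polymers. {\it Ann. Probab.} {\bf 40} (2012), 695--713.

\bibitem{T95} B. T\'oth. The ``true'' self-avoiding walk with bond repulsion on $\Z$: limit theorems. {\it Ann. Probab.} {\bf 23} (1995), 1523--1556.

\bibitem{TV11} B. T\'oth and B. Vet\H{o}. Continuous time ``true'' self-avoiding random walk on $\Z$. {\it ALEA} {\bf 8} (2011), 59--75.

\bibitem{TW98} B. T\'oth and W. Werner. The true self-repelling motion. {\it Probab. Theory Related Fields} {\bf 111} (1998), 375--452.

\end{thebibliography}

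\end{document}
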